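\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cc}{{\mathfrak c}}

\title[Invariant measures for BO]
{Invariant measures for the Benjamin-Ono equation: all positive regularities and white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\mu_s$ be the gaussian measure associated with the $H^s$ norm on the circle. For every real $s>0$ we prove that the Birkhoff map of the Benjamin-Ono equation sends $\mu_s$ to a measure equivalent to a product of gaussians. Hence $\mu_s$ is equivalent to an invariant probability measure, and we can describe all the invariant measures which are absolutely continuous with respect to $\mu_s$. The range $s>0$ is the whole range in which the flow is defined deterministically. We also treat the endpoint $s=0$: after a renormalization by a translation, the solutions with regularized white noise data converge to a global flow which preserves white noise. The main ingredient is an orthogonal expansion of the inverse Birkhoff map, combined with an integration by parts on the manifolds of finite gap potentials.
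\end{abstract}
\maketitle

\section{Introduction}
For every integer $k\geq 1$ the Benjamin-Ono equation has a conservation law at the level of $H^{k/2}$, and a weighted gaussian measure was attached to it in \cite{tz,TV}. Tzvetkov and Visciglia proved that these measures are invariant, first for even $k\geq 6$ in \cite{TV2} and then for all $k\geq 4$ in \cite{TV3}. The case $k=1$ is due to Deng \cite{D}, and the cases $k=2,3$ to Deng, Tzvetkov and Visciglia \cite{DTV}. These proofs start from a polynomial conservation law and go through Galerkin truncations. In the present paper we use a different method, which produces invariant measures of gaussian type for every real $k\geq 0$.

We write the equation as
\begin{equation}\label{bo}
\partial_t u=H\partial_x^2u-\partial_x(u^2),\quad u(0)=u_0,\quad (t,x)\in\R\times\T,\quad \T=\R/2\pi\Z .
\end{equation}
The form used in \cite{TV3} is satisfied by $-2u(-t,x)$. Let $H^\sigma_0$ be the Sobolev space of real distributions with zero mean, and let $h^\sigma$ be the space of sequences $(\zeta_n)_{n\geq1}$ with $\sum n^{2\sigma}|\zeta_n|^2<\infty$. The deterministic theory is due to G\'erard, Kappeler and Topalov (see also \cite{KLV}).

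\begin{thm}[\cite{GK,GKT}]\label{old}
For every $\sigma>-1/2$, equation \eqref{bo} is globally well-posed in $H^\sigma_0$. The Birkhoff map $\B:u\mapsto\zeta$ is a homeomorphism from $H^\sigma_0$ onto $h^{\sigma+1/2}$, and for $-1/2<\sigma<0$ it is bounded on bounded sets. In these coordinates the flow $\Phi_t$ reads
$$
\zeta_n(t)=e^{it\omega_n}\zeta_n(0),\qquad \omega_n=n^2-2\sum_{k\geq1}\min(n,k)|\zeta_k|^2 .
$$
Neither the flow nor $\B$ extends continuously to $H^{-1/2}_0$.
\end{thm}

Fix $\beta>0$. Let $(g_n)_{n\geq1}$ be independent standard complex gaussians, with $\E|g_n|^2=1$, and set $g_{-n}=\overline{g_n}$. For real $s\geq0$ we denote by $\mu_s$ and $\nu_s$ the laws of
$$
\sum_{n\neq0}\frac{g_n}{\sqrt\beta\,|n|^s}e^{inx}
\qquad\hbox{and}\qquad
\Big(\frac{g_n}{\sqrt{w_n}}\Big)_{n\geq1},\quad\hbox{where } w_n=\beta n^{1+2s}.
$$
The measures of \cite{TV3} have a density with respect to $\mu_{k/2}$, and $\mu_0$ is white noise. We have $\mu_s(H^\sigma_0)=1$ if and only if $\sigma<s-1/2$. Thus Theorem~\ref{old} applies $\mu_s$-almost surely exactly when $s>0$.

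For $s>0$ set $\rho_s=(\B^{-1})_*\nu_s$. Tzvetkov \cite{tz2} observed that such measures are invariant under $\Phi_t$, and conjectured that they are absolutely continuous with respect to gaussian measures. Our first result proves this for all $\rho_s$, together with the reverse absolute continuity.

\begin{thm}\label{main1}
For every real $s>0$ the invariant probability measure $\rho_s$ is equivalent to $\mu_s$. The relative entropy $\int\log(d\rho_s/d\mu_s)\,d\rho_s$ is finite, and it is $O(s)$ as $s\to0$.
\end{thm}

\begin{cor}\label{class}
Let $s>0$. Then $(\Phi_t)_*\mu_s$ is equivalent to $\mu_s$ for every $t$. A finite measure, absolutely continuous with respect to $\mu_s$, is invariant if and only if its density with respect to $\rho_s$ is a function of the actions $(|\zeta_n|^2)_{n\geq1}$.
\end{cor}

In particular the measures of \cite{D,DTV,TV2,TV3} are all of this form.

Extending the Birkhoff map and the flow to white noise is stated as an open problem in \cite{tz2}, where the expected renormalized frequencies are also identified. Our second result solves it. We call \emph{regularization} a sequence of functions $\chi_j:\N\to[0,1]$ such that $\chi_j(n)\to1$ as $j\to\infty$ for each $n$, and such that each $\chi_j$ is $O(n^{-\varepsilon_j})$ for some $\varepsilon_j>0$. The Dirichlet projectors are an example. If $u_0$ has law $\mu_0$, we set
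$$
u_0^j=\chi_j(|\partial_x|)u_0,\qquad \cc_j=\sum_{n\geq1}\frac{\chi_j(n)^2}{\beta n},\qquad v_j(t,x)=(\Phi_tu_0^j)(x+2\cc_jt).
$$
When $u_0^j$ is smooth, $v_j$ is the classical solution of $\partial_tv=H\partial_x^2v-\partial_x(v^2-2\cc_jv)$ with datum $u_0^j$.

\begin{thm}\label{main2}
Let $u_0$ have law $\mu_0$ and let $\sigma>1/2$.
\begin{itemize}
\item[(i)] For every regularization, each coordinate of $\B(u_0^j)$ converges in probability. The limit $\B(u_0)$ does not depend on the regularization. The extended map $\B$ is invertible up to null sets and $\B_*\mu_0=\nu_0$.
\item[(ii)] For every regularization, $v_j$ converges in probability in ${\mathcal D}'(\R\times\T)$ to a limit $v$ which does not depend on the regularization. Almost surely $v\in C(\R;H_0^{-\sigma})$ and $v(0)=u_0$. If $\chi_j(n)=n^{-s_j}$ with $s_j\downarrow0$, then $v_j\to v$ in probability in $C([-T,T];H^{-\sigma}_0)$ for every $T$.
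\item[(iii)] The maps $\widetilde\Phi_t:u_0\mapsto v(t)$ preserve $\mu_0$, and $\widetilde\Phi_{t+t'}=\widetilde\Phi_t\circ\widetilde\Phi_{t'}$ almost surely. They act on $\zeta=\B(u_0)$ by $\zeta_n\mapsto e^{it\widetilde\omega_n}\zeta_n$, where
$$
\widetilde\omega_n=n^2-2\sum_{k\geq1}\Big(\min(n,k)|\zeta_k|^2-\frac n{\beta k}\Big).
$$
\end{itemize}
\end{thm}

The invariance of white noise was known for KdV \cite{QV,Oh}, where white noise lies inside the range of deterministic well-posedness. A construction for the cubic Schr\"odinger equation is presented in the recent preprint \cite{Dey}.

We now explain the proofs. Finite gap potentials are logarithmic derivatives of polynomials $Q$. We expand $Q$ as a sum over finite sets of integers, whose terms are orthogonal under $\nu_s$ and have explicit moduli. This is a version, in Birkhoff coordinates, of the multi-phase formula of Satsuma and Ishimori \cite{SI} (see also \cite{W}), and its coefficients are those of the Ruijsenaars--Schneider Hamiltonians \cite{RS}. The finite gap manifolds replace the Galerkin spaces. They are complex submanifolds of the space of Fourier coefficients, and an integration by parts on them (the classical KMS condition, cf.\ \cite{AGGLM}) gives the logarithmic derivatives of $\rho_s$. The expansion shows that these are close to the logarithmic derivatives of $\mu_s$. We then conclude by the logarithmic Sobolev inequality, as in \cite{BR}. For white noise we renormalize the Lax operator by an exponential conjugation, in the spirit of \cite{T,HL}. The bound $O(s)$ in Theorem~\ref{main1} identifies the law of its spectral data.

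Some questions are left open. For a general regularization we prove convergence of $v_j$ only as space-time distributions, and we give no uniqueness class for $v$. The conjecture in \cite{tz2} also proposes an explicit density for the image of the Gibbs measure, which we do not address.

Throughout the paper, implicit constants may depend on $\beta$, on integrability exponents and on $s$. In Sections \ref{sec2}, \ref{sec3}, \ref{sec5} and \ref{sec8} they are uniform for $0<s\leq1/8$, unless we say otherwise. We write $\|\cdot\|_q$ for the $L^q$ norm on the probability space.

\section{Some useful identities and moment bounds}\label{sec2}
Let $D=-i\partial_x$, let $\Pi$ be the projector on nonnegative frequencies, and let $L^2_+=\Pi L^2$, with $\langle f|g\rangle=\frac1{2\pi}\int f\bar g$. Let $S$ be the multiplication by $e^{ix}$, and $T_uf=\Pi(uf)$. We regard elements of $L^2_+$ as holomorphic functions on the disc, so that $D=z\partial_z$. To a real $u$ with zero mean we associate
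$$
y_n=\frac{\hat u(n)}{\sqrt n},\qquad X(z)=\sum_{n\geq1}\frac{\hat u(n)}nz^n,\qquad Q=e^{-X}=\sum_{k\geq0}e_kz^k .
$$
Thus $\Pi u=DX=-DQ/Q$. If we give $y_n$ the degree $n$, then $e_k$ is a homogeneous polynomial of degree $k$ in the $y_n$, and conversely. For $\zeta=\B(u)$ we set
$$
\gamma_n=|\zeta_n|^2,\quad \theta_n=\arg\zeta_n,\quad\theta_0=0,\quad \lambda_n=n-\sum_{k>n}\gamma_k .
$$
With $\omega_0=0$, we have $\omega_{n+1}-\omega_n=2\lambda_n+1$. We use the following facts from \cite{GK}.

\smallskip\noindent
(A) For $u\in H^0_0$, the eigenvalues of $L_u=D-T_u$ on $L^2_+$ are the $\lambda_n$, $n\geq0$. There is an orthonormal basis of eigenfunctions $f_n$, continuous in $u$, with $\langle1|f_0\rangle>0$ and $\langle f_{n+1}|Sf_n\rangle>0$, such that $\zeta_n$ is a positive multiple of $\langle 1|f_n\rangle$. The numbers $M_{np}=\langle f_p|Sf_n\rangle$ satisfy
$$
(\lambda_p-\lambda_n-1)M_{np}=-\langle f_p|1\rangle\langle u|Sf_n\rangle .
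$$
(B) The set ${\mathcal U}_N=\{u:\gamma_N>0,\ \gamma_n=0\hbox{ for }n>N\}$ consists of the $u$ for which $Q$ is a polynomial of degree $N$ with no zero in the closed disc. On ${\mathcal U}_N$ we have $Q(z)=\det(1-zM)$, where $M=(M_{np})_{0\leq n,p<N}$. The map $\B:{\mathcal U}_N\to\C^{N-1}\times\C^*$ is a symplectic diffeomorphism, that is,
\begin{equation}\label{sympl}
\sum_{n\geq1}dy_n\wedge d\bar y_n=\sum_{n=1}^Nd\zeta_n\wedge d\bar\zeta_n\quad\hbox{on }{\mathcal U}_N .
\end{equation}

\smallskip
Let $I$ be a finite subset of $\{0,1,2,\dots\}$. We denote by $\partial I$ the set of $x\geq1$ such that exactly one of $x-1$, $x$ belongs to $I$. The map $I\mapsto\partial I$ is a bijection onto the finite subsets of $\{1,2,\dots\}$. For $I\neq\emptyset$ we write
$$
\partial I=\{x_1<\dots<x_r\},\quad x_0=0,\quad x_{r+1}=\infty,\quad \ell_i=x_i-x_{i-1},\quad b(I)=x_r,
$$
so that $I=[x_{r-1},x_r)\cup[x_{r-3},x_{r-2})\cup\cdots$. For an arbitrary $\zeta\in\C^\N$ and $0\leq n<p$, set $d_{np}=d_{pn}=p-n+\sum_{n<k\leq p}\gamma_k$. We define $c_\emptyset=1$ and
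\begin{equation}\label{cI}
c_I(\zeta)=\prod_{n\in I}e^{i(\theta_{n+1}-\theta_n)}\prod_{n\in I,\ p\notin I}\big(1-d_{np}^{-2}\big)^{1/2}.
\end{equation}
The first product equals $e^{i(\theta_{x_r}-\theta_{x_{r-1}}+\cdots)}$. Every factor of the second is at most $1$ and increases with the $\gamma_k$. Keeping only the pairs $\{x-1,x\}$ we get
\begin{equation}\label{crude}
|c_I|^2\leq\prod_{x\in\partial I}2\gamma_x .
\end{equation}
In particular $c_I$ is well defined when some $\zeta_x$ vanish. Since $d_{np}\geq|p-n|$, it is continuous on $\C^\N$ for the product topology.

\begin{prop}\label{expan}
If $u\in{\mathcal U}_N$ and $\gamma_1,\dots,\gamma_N>0$, then for $I\subset[0,N)$
\begin{equation}\label{minor}
\det(M_{np})_{n,p\in I}=(-1)^{|I|}c_I .
\end{equation}
Consequently $Q(z)=\sum_Ic_Iz^{|I|}$ whenever $\B(u)$ is finitely supported, and $\langle f_n|Sf_n\rangle=-c_{\{n\}}$ for every $u\in H^0_0$.
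\end{prop}
\begin{proof}
Set $a_n=-\langle u|Sf_n\rangle$ and $b_p=\langle f_p|1\rangle$. For $n<N$ we have $M_{np}=a_nb_p/(\lambda_p-\lambda_n-1)$, and $b_p=0$ for $p>N$. Since $M_{n,n+1}>0$, we get $a_n\neq0$ and $\arg a_n=\theta_{n+1}$. Hence $-M_{nn}=a_nb_n$ has argument $\theta_{n+1}-\theta_n$.

Let $G(z)=\sum_{p\leq N}|b_p|^2/(\lambda_p-z)$. By Parseval's identity, the relations $\langle1|Sf_n\rangle=0$ and $\|Sf_n\|_{L^2}=1$ give $G(\lambda_n+1)=0$ and $|a_n|^2G'(\lambda_n+1)=1$ for $n<N$. As $\sum|b_p|^2=1$, we obtain
$$
G(z)=\frac{\prod_{n<N}(\lambda_n+1-z)}{\prod_{p\leq N}(\lambda_p-z)} .
$$
Computing $|b_n|^2$ as a residue, we find
$$
|M_{nn}|^2=\frac{|b_n|^2}{G'(\lambda_n+1)}=\frac{\lambda_N-\lambda_n-1}{\lambda_N-\lambda_n}\prod_{p<N,\,p\neq n}\big(1-d_{np}^{-2}\big)=\prod_{p\geq0,\,p\neq n}\big(1-d_{np}^{-2}\big),
$$
because the product over $p\geq N$ telescopes. Cauchy's determinant formula gives
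$$
\det(M_{np})_{n,p\in I}=\prod_{n\in I}M_{nn}\prod_{n,p\in I,\ n<p}\big(1-d_{np}^{-2}\big)^{-1},
$$
and \eqref{minor} follows. The last two assertions follow from (B), from the expansion of $\det(1-zM)$ in principal minors, and by continuity.
\end{proof}

\begin{lem}\label{point}
For $I\neq\emptyset$ we have
$$
|c_I|^2\leq\prod_{i=1}^r\Big[\gamma_{x_i}(1+\gamma_{x_i})^2\Big(\frac1{\ell_i}+\frac1{\ell_{i+1}}\Big)\prod_{\substack{x_{i-1}<k<x_{i+1}\\k\neq x_i}}\Big(1+\frac{\gamma_k}{|k-x_i|}\Big)\Big].
$$
\end{lem}
\begin{proof}
In \eqref{cI} we keep only the pairs with $x_{i-1}\leq n<x_i\leq p<x_{i+1}$ for some $i$. Fix $i$ and put $x=x_i$. The pair $(x-1,x)$ contributes at most $2\gamma_x$ to $|c_I|^2$. When all the $\gamma_k$ vanish, the product over the other pairs telescopes to $\frac12(1/\ell_i+1/\ell_{i+1})$.

To restore the $\gamma_k$, consider for $d\geq2$ the function
$$
\phi_d(\gamma)=\log\frac{1-(d+\gamma)^{-2}}{1-d^{-2}}=\psi(d+1)-2\psi(d)+\psi(d-1),\qquad\psi(d)=\log\Big(1+\frac\gamma d\Big).
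$$
It is nonnegative and concave in $\gamma\geq0$, hence subadditive. Let $l=|k-x|$. At most $(d-l)_+$ of our pairs satisfy $p-n=d$ and $n<k\leq p$, and there is none unless $x_{i-1}<k<x_{i+1}$. Summation by parts gives $\sum_{d>l}(d-l)\phi_d=\psi(l)$ for $l\geq1$, and $\sum_{d\geq2}d\,\phi_d=2\psi(1)-\psi(2)\leq2\psi(1)$. This yields the claimed factors.
\end{proof}

We introduce the weights
$$
\varpi_s(I)=\prod_{i=1}^rx_i^{-1-2s}\Big(\frac1{\ell_i}+\frac1{\ell_{i+1}}\Big).
$$

\begin{lem}\label{moment}
Let $\zeta$ have law $\nu_s$ and let $2\leq q<\infty$. There is $A=A(q,\beta)$ such that $\|c_I\|_q^2\leq A^r\varpi_s(I)$ for $I\neq\emptyset$. Moreover, if the coefficients $a_I$ depend only on the actions, then
\begin{equation}\label{bonami}
\Big\|\sum_{I\neq\emptyset}a_Ic_I\Big\|_q^2\leq\sum_{I\neq\emptyset}(q-1)^r\|a_Ic_I\|_q^2 .
\end{equation}
\end{lem}
\begin{proof}
The $\gamma_k$ are independent exponential variables of mean $1/w_k\leq1/(\beta k)$. We apply Lemma~\ref{point}. For $x\in\partial I$ the variable $\gamma_x$ appears only through $\gamma_x(1+\gamma_x)^2$, whose $L^{q/2}$ norm is $\lesssim1/w_x$. For $k\notin\partial I$ the variable $\gamma_k$ appears in at most two factors, and
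$$
\E\big[(1+\gamma_k/l)^{q/2}(1+\gamma_k/l')^{q/2}\big]\leq1+\frac Ck\Big(\frac1l+\frac1{l'}\Big).
$$
Since $\sum_{k\neq x}k^{-1}|k-x|^{-1}$ is bounded uniformly in $x$, the first claim follows.

Replacing each $\zeta_x$ by $\epsilon_x\zeta_x$, with independent random signs, preserves $\nu_s$ and multiplies $c_I$ by $\prod_{x\in\partial I}\epsilon_x$. Bonami's inequality \cite{Bon} states that $\|\sum_Ea_E\prod_{x\in E}\epsilon_x\|_q^2\leq\sum_E(q-1)^{|E|}|a_E|^2$. We apply it for fixed $\zeta$, and then use Minkowski's inequality to get \eqref{bonami}.
\end{proof}

\section{Some summation inequalities}\label{sec3}
For $I\neq\emptyset$ we set $m(I)=\min(|I|,b(I)-|I|)$. It vanishes exactly when $r=1$.

\begin{lem}\label{sum1}
For every $A\geq1$ we have
$$
\sum_{b(I)=b}A^r\varpi_0(I)\lesssim_A b^{-2},\qquad\sum_{b(I)=b}A^r\varpi_0(I)\,m(I)^{3/2}\lesssim_A b^{-3/2}.
$$
\end{lem}
\begin{proof}
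We begin with a Gronwall type statement. Let $\eta\geq0$ and let $U,V\geq0$ satisfy, for all $b\geq1$,
\begin{equation}\label{rec}
\begin{split}
U(b)&\leq Cb^\eta+\sum_{1\leq a<b}\frac Aa\Big(V(a)+\frac{U(a)}{b-a}\Big),\\
V(b)&\leq Cb^{\eta-1}+\sum_{1\leq a<b}\frac A{a(b-a)}\Big(V(a)+\frac{U(a)}{b-a}\Big).
\end{split}
\end{equation}
Then $U(b)\lesssim b^\eta$ and $V(b)\lesssim b^{\eta-1}$. Indeed, let $U_*$ and $V_*$ be the maxima of $b^{-\eta}U(b)$ and $b^{1-\eta}V(b)$ over a finite range $[1,b_0]$. The terms with $a<a_0$ can be absorbed in $C$. The sums over $a_0\leq a<b$ of $a^{-2}$, of $a^{-1}(b-a)^{-1}$ and of $ba^{-2}(b-a)^{-1}$ tend to $0$ as $a_0\to\infty$, uniformly in $b$. The sum of $ba^{-1}(b-a)^{-2}$ is bounded. Hence, for any $\varepsilon>0$,
$$
U_*\leq C_\varepsilon+\varepsilon(U_*+V_*),\qquad V_*\leq C_\varepsilon+\varepsilon V_*+C_AU_*,
$$
and it suffices to take $\varepsilon$ small.

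Now let $\varpi'(I)=\prod_{i<r}Ax_i^{-1}(1/\ell_i+1/\ell_{i+1})$, so that $A^r\varpi_0(I)=A\varpi'(I)/(b\ell_r)$. Set
$$
U(b)=\sum_{b(I)=b}\varpi'(I),\qquad V(b)=\sum_{b(I)=b}\varpi'(I)/\ell_r .
$$
If $r\geq2$ and $a=x_{r-1}$, then $I'=[0,a)\setminus I$ has boundary $\partial I\setminus\{b\}$. Summing first over $I'$ gives \eqref{rec} with $\eta=0$ and $C=1$. Thus $U\lesssim1$ and $V(b)\lesssim1/b$, which is the first bound.

Define $U_1,V_1$ in the same way with the extra factor $m(I)^{3/2}$. We have $|I'|=b-|I|$ and $a-|I'|=|I|-(b-a)$. Hence $m(I)\leq m(I')+b-a$, and also $m(I)\leq a$. Therefore
$$
m(I)^{3/2}\leq2m(I')^{3/2}+2\min(a,b-a)^{3/2}.
$$
By the bounds on $U$ and $V$, the last term contributes to $U_1(b)$ and $V_1(b)$ at most a constant times
$$
\sum_{a<b}\frac{\min(a,b-a)^{1/2}}a\lesssim b^{1/2}\quad\hbox{and}\quad\sum_{a<b}\frac{\min(a,b-a)^{1/2}}{a(b-a)}\lesssim b^{-1/2}
$$
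respectively. So $U_1,V_1$ satisfy \eqref{rec} with $\eta=1/2$ and $2A$ in place of $A$. This gives the second bound.
\end{proof}

Since $\varpi_s(I)\leq b(I)^{-2s}\varpi_0(I)$, Lemmas \ref{moment} and \ref{sum1} imply
\begin{equation}\label{basic}
\Big\|\sum_{I\neq\emptyset}a_Ic_I\Big\|_q^2\lesssim\sum_{b\geq1}b^{-2-2s}\max_{b(I)=b}\|a_I\|_{2q}^2
\end{equation}
for coefficients depending only on the actions. Next, with $w_0=0$, we set
$$
w(I)=\sum_{n\in I}(w_{n+1}-w_n).
$$
The increments $w_{n+1}-w_n$ are nondecreasing, so $w(I)\geq w_{|I|}\geq\beta|I|$.

\begin{lem}\label{sum2}
Let $s>0$ and $s'=\min(s,1/8)$. For every $A\geq1$,
$$
\sum_{I\neq\emptyset}A^r\varpi_s(I)\,|I|^{-2s}\big(w(I)-w_{|I|}\big)^2\lesssim_A s^2/s' .
$$
\end{lem}
\begin{proof}
The terms with $r=1$ vanish. Let $r\geq2$, $k=|I|$, $b=x_r$, $a=x_{r-1}$, $m=m(I)$ and $\tau=m/b\leq1/2$. Monotonicity of the increments gives $w(I)\leq w_b-w_{b-k}$. Using $1-\tau^{2s}\leq2s\log(1/\tau)$, we get
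$$
0\leq w(I)-w_k\leq w_b\big(1-\tau^{1+2s}-(1-\tau)^{1+2s}\big)\lesssim s\,b^{1+2s}\tau^{7/8}.
$$
If $k\geq b/2$ then $a\geq b-k=m$. If $k<b/2$ then $k=m$ and $a>b/2$. In both cases $(kab)^{-2s}\lesssim b^{-4s}m^{-2s'}$. Hence the general term is
$$
\lesssim A^r\varpi_0(I)\,s^2b^{1/4}m^{7/4-2s'}\leq A^r\varpi_0(I)\,s^2b^{1/2-2s'}m^{3/2}.
$$
By Lemma~\ref{sum1} the sum is $\lesssim s^2\sum_bb^{-1-2s'}$.
\end{proof}

\section{On the logarithmic derivatives of $\rho_s$}\label{sec4}
In this section $s>0$ is fixed, $\zeta$ has law $\nu_s$, and $u=\B^{-1}(\zeta)$. Let $\pi_N\zeta=(\zeta_1,\dots,\zeta_N,0,\dots)$. A superscript $N$ refers to $u^N=\B^{-1}(\pi_N\zeta)$, which belongs to ${\mathcal U}_N$ almost surely. By Theorem~\ref{old}, $X^N\to X$ almost surely in some $H^\sigma$ with $\sigma>1/2$. Since this space is an algebra, $(Q^N)^{\pm1}\to Q^{\pm1}$ in it as well.

Consider the derivation
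$$
W=\sum_{k\geq1}w_k\big(\zeta_k\partial_{\zeta_k}-\bar\zeta_k\partial_{\bar\zeta_k}\big)=-i\sum_{k\geq1}w_k\partial_{\theta_k},\qquad\hbox{for which}\quad Wc_I=w(I)c_I .
$$
We have $c_I(\pi_N\zeta)=a_I^Nc_I(\zeta)$, where $a_I^N\in[0,1]$ depends only on the actions and tends to $1$ almost surely. By Proposition~\ref{expan}, Lemmas \ref{moment}, \ref{sum1}, \ref{sum2} and dominated convergence,
$$
e_k^N\to e_k=\sum_{|I|=k}c_I,\qquad We_k^N\to We_k:=\sum_{|I|=k}w(I)c_I
$$
in every $L^q$, $q<\infty$. We set $WQ=\sum_k(We_k)z^k$ and $WX=-(WQ)/Q$, and we define $Wy_n$ as $\sqrt n$ times the $n$-th coefficient of $WX$. Then $Wy_n^N\to Wy_n$ in every $L^q$, $q<\infty$.

For functions on $\C^N$ put $\{F,G\}=\sum_{k\leq N}(\partial_{\zeta_k}F\,\partial_{\bar\zeta_k}G-\partial_{\bar\zeta_k}F\,\partial_{\zeta_k}G)$. If $F,G$ are smooth with polynomially bounded derivatives, gaussian integration by parts gives
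\begin{equation}\label{kms}
\E\{F,\bar G\}=\E\big[F\,\overline{WG}\big].
\end{equation}
By \eqref{cI}, the functions $c_I(\pi_N\zeta)$, and hence the $y_n^N$, are of this type.

By (B), ${\mathcal U}_N$ is a complex submanifold of the space $\ell^2$ of sequences $(y_n)$, parametrized by the coefficients of $Q$. Let $P^N$ be the orthogonal projector of $\ell^2$ onto its tangent space at $u^N$. We can compute the bracket from the left-hand side of \eqref{sympl}, in holomorphic coordinates which are orthonormal at $u^N$. If $F$ is a smooth function of finitely many $y_n^N$, and $G$ is a holomorphic polynomial in them, this gives
\begin{equation}\label{kahler}
\{F,\bar y_n^N\}=\sum_lP^N_{ln}\,\partial_{y_l}F,\qquad\{G,\bar G\}\leq\sum_l|\partial_{y_l}G|^2 .
\end{equation}

\begin{lem}\label{invQ}
For every $q\geq1$ and $|z|<1$ we have $\E|Q(z)|^{-2q}\leq\exp\big(\pi^2q^2/(6\beta)\big)$.
\end{lem}
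\begin{proof}
Let $G$ be a holomorphic polynomial in the $y_n$, homogeneous of degree $k$. At $u^N$ it is a linear combination of products $c_{I_1}\cdots c_{I_l}$ with $\sum|I_i|=k$. These are eigenfunctions of the symmetric operator $W$, with eigenvalues at least $\beta k$. By \eqref{kms} and \eqref{kahler},
$$
\beta k\,\E|G(u^N)|^2\leq\sum_n\E|\partial_{y_n}G(u^N)|^2 .
$$
If $u^N$ is replaced by white noise, for which $\E|y_n|^2=1/(\beta n)$, this becomes an equality, as one checks on monomials. Induction on $k$ gives $\E|G(u^N)|^2\leq\int|G|^2d\mu_0$, and the same holds for $u$ by Fatou's lemma.

We apply this to the Taylor coefficients of $Q^{-q}=e^{qX}$. They are mutually orthogonal, because $\zeta_n\mapsto e^{ina}\zeta_n$ preserves $\nu_s$ and changes $Q(z)$ into $Q(e^{ia}z)$. Hence
$$
\E|e^{qX(z)}|^2\leq\int|e^{qX(z)}|^2d\mu_0=\exp\Big(q^2\sum_{n\geq1}\frac{|z|^{2n}}{\beta n^2}\Big).\qedhere
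$$
\end{proof}

\begin{prop}\label{ibp}
Let $F$ be a smooth function of finitely many $y_l$, bounded together with its derivatives. Then $\E[\partial_{y_n}F]=\E[F\,\overline{Wy_n}]$ for every $n\geq1$.
\end{prop}
\begin{proof}
By \eqref{kms} and \eqref{kahler}, it is enough to prove that $P^N_{ln}\to\delta_{ln}$ in probability. In terms of $X$, the norm of $\ell^2$ is the Dirichlet norm $\|f\|_{\mathcal D}^2=\sum_ll|f_l|^2$. The tangent space consists of the functions $p/Q^N$, where $p$ is a polynomial of degree at most $N$ with $p(0)=0$. We must show that the distance from $z^n$ to this space tends to zero.

Take $p=z^n\sum_{k\leq N-n}e_k^Nz^k$. Then
$$
\Big\|z^n-\frac p{Q^N}\Big\|_{\mathcal D}\leq\sum_{N-n<k\leq N}|e^N_k|\,\Big\|\frac{z^{k+n}}{Q^N}\Big\|_{\mathcal D}\lesssim\Big\|\frac1{Q^N}\Big\|_{H^{1/2}}\sqrt N\sum_{N-n<k\leq N}|e_k^N| .
$$
The first factor is almost surely bounded. Since $b(I)\geq|I|$, estimate \eqref{basic} gives $\E|e_k^N|^2\lesssim k^{-1-2s}$. So the right-hand side tends to zero in probability.
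\end{proof}

\section{Estimates for $\|Wy_n-w_ny_n\|_{L^2(d\nu_s)}$}\label{sec5}
Under $\mu_s$, Proposition~\ref{ibp} holds with $w_ny_n$ in place of $Wy_n$. We now estimate the difference.

\begin{prop}\label{fisher}
For every $s>0$ the quantity ${\mathcal F}_s=\sum_{n\geq1}w_n^{-1}\E|Wy_n-w_ny_n|^2$ is finite. For $s\leq1/8$ we have ${\mathcal F}_s\lesssim s$.
\end{prop}
\begin{proof}
For $f=\sum_{n\geq1}f_nz^n$ write $\|f\|_{(-s)}^2=\sum n^{-2s}|f_n|^2$, $w(D)f=\sum w_nf_nz^n$ and $f[\tau]=f(e^{-\tau})$. We have $\beta{\mathcal F}_s=\E\|WX-w(D)X\|_{(-s)}^2$, and
$$
WX-w(D)X=-\frac GQ-R,\qquad G=WQ-w(D)Q,\qquad R=\frac{w(D)Q}Q+w(D)X .
$$
The laws of $G/Q$ and $R$ are invariant under rotations of $z$. For such functions,
\begin{equation}\label{bergman}
\E\|f\|_{(-s)}^2=\frac{4^s}{\Gamma(2s)}\int_0^\infty\E|f[\tau]|^2\tau^{2s-1}d\tau,\qquad
\E\|f\|_{(-s)}^2\lesssim\int_0^1\E|Df[\tau]|^2\tau^{1+2s}d\tau .
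\end{equation}

\medskip\noindent
{\bf Estimate for $G/Q$.} By H\"older's inequality and Lemmas \ref{invQ} and \ref{moment},
$$
\E|(G/Q)[\tau]|^2\lesssim\|G[\tau]\|_4^2\leq\sum_{I\neq\emptyset}A^r\varpi_s(I)\big(w(I)-w_{|I|}\big)^2e^{-2\tau|I|}
$$
for some $A$. The first formula in \eqref{bergman} turns $e^{-2\tau|I|}$ into $|I|^{-2s}$. By Lemma~\ref{sum2}, $\E\|G/Q\|_{(-s)}^2\lesssim s^2/s'$.

\medskip\noindent
{\bf Pointwise bounds.} Let $\alpha\in(1/2,s+1/2]$ be a non-integer. By \eqref{basic} we have $\|Q[\tau]\|_q\lesssim1$ and, for $j\geq1$ and $\tau\leq1$,
$$
\|D^jQ[\tau]\|_q^2\lesssim\sum_bb^{-1-2\alpha}\min(b,1/\tau)^{2j}\lesssim\tau^{-2(j-\alpha)_+}.
$$
For $\tau\geq1$ we have $\|D^jQ[\tau]\|_q\lesssim e^{-\tau}$. The function $D^jX+D^jQ/Q$ is a linear combination of products of at least two factors $D^{j_i}Q/Q$, with $j_i\geq1$ and $\sum j_i=j$. Put $\eta=\min(\alpha,1)$. For such products $\sum(j_i-\alpha)_+\leq(j-\alpha-\eta)_+$. Using Lemma~\ref{invQ}, we obtain for all $\tau>0$
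\begin{equation}\label{DX}
\begin{split}
\|D^jQ[\tau]\|_q+\|D^jX[\tau]\|_q&\lesssim\tau^{-(j-\alpha)_+}e^{-\tau/2},\\
\|(D^jX+D^jQ/Q)[\tau]\|_q&\lesssim\tau^{-(j-\alpha-\eta)_+}e^{-\tau/2}.
\end{split}
\end{equation}
Since $D=-\partial_\tau$, integrating the case $j=1$ gives
\begin{equation}\label{ratio}
\Big\|\frac{Q[\tau+h]}{Q[\tau]}-1\Big\|_q\lesssim\min\big(1,\,h^\eta,\,h\tau^{\eta-1}\big),\qquad h>0 .
\end{equation}
When $s\leq1/8$ and $\alpha=s+1/2$, these bounds are uniform in $s$.

\medskip\noindent
{\bf Estimate for $R$, for fixed $s>0$.} In this step the constants depend on $s$. Choose $\alpha<s+1/2$ so close to $s+1/2$ that $\alpha+\eta>1+s$, and choose an integer $j>1+2s$. From the identity $\Gamma(j-1-2s)\,n^{1+2s}=\int_0^\infty h^{j-2-2s}n^je^{-nh}dh$ we get
$$
R[\tau]=\frac\beta{\Gamma(j-1-2s)}\int_0^\infty h^{j-2-2s}\Big(\frac{D^jQ[\tau+h]}{Q[\tau]}+D^jX[\tau+h]\Big)dh .
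$$
The bracket equals
$$
\frac{Q[\tau+h]}{Q[\tau]}\,(D^jX+D^jQ/Q)[\tau+h]-\Big(\frac{Q[\tau+h]}{Q[\tau]}-1\Big)D^jX[\tau+h].
$$
By \eqref{DX} and \eqref{ratio}, its $L^2$ norm is $\lesssim(\tau+h)^{\alpha+\eta-j}e^{-\tau/2}$. Since $\alpha+\eta<1+2s$, it follows that $\|R[\tau]\|_2\lesssim\tau^{\alpha+\eta-1-2s}e^{-\tau/2}$. Since $\alpha+\eta>1+s$, the first integral in \eqref{bergman} converges.

\medskip\noindent
{\bf Estimate for $R$, for $s\leq1/8$.} Take $\alpha=\eta=s+1/2$. We now use the identity
$$
\Gamma(-1-2s)\,n^{1+2s}=\int_0^\infty(e^{-nh}-1+nh)h^{-2-2s}dh,
$$
in which $1/\Gamma(-1-2s)=O(s)$. Let $\delta=X[\tau]-X[\tau+h]$, so that $e^\delta=Q[\tau+h]/Q[\tau]$. The terms which are linear in $h$ cancel, and we find
$$
R[\tau]=\frac\beta{\Gamma(-1-2s)}\int_0^\infty(e^\delta-1-\delta)\frac{dh}{h^{2+2s}},\qquad
DR[\tau]=\frac\beta{\Gamma(-1-2s)}\int_0^\infty(e^\delta-1)D\delta\,\frac{dh}{h^{2+2s}} .
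$$
By \eqref{DX}, $\|D\delta\|_4\lesssim\min(h\tau^{\alpha-2},\tau^{\alpha-1})$. Together with \eqref{ratio}, this gives
$$
\|DR[\tau]\|_2\lesssim s\int_0^\tau\tau^{2\alpha-3}h^{-2s}dh+s\int_\tau^\infty\tau^{\alpha-1}h^{\alpha-2-2s}dh\lesssim\frac s\tau .
$$
The second formula in \eqref{bergman} yields $\E\|R\|_{(-s)}^2\lesssim s^2\int_0^1\tau^{2s-1}d\tau\lesssim s$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec6}
We regard $Wy_n$ as a function of $u$, defined $\rho_s$-almost everywhere.

\subsection{Proof of $\rho_s\ll\mu_s$}
Under $\mu_s$ the $y_n$ are independent complex gaussians of variance $1/w_n$. By Proposition~\ref{ibp}, the first derivatives of the law of $(y_1,\dots,y_K)$ under $\rho_s$ are finite measures. So this law has a density $f_K$ with respect to the corresponding marginal of $\mu_s$, and for $n\leq K$
$$
\partial_{y_n}f_K=-f_K\,\E\big[\,\overline{Wy_n-w_ny_n}\;\big|\;y_1,\dots,y_K\big].
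$$
The gaussian logarithmic Sobolev inequality \cite{Gr} and Jensen's inequality give
$$
\int f_K\log f_K\,d\mu_s\leq\sum_{n\leq K}\frac1{w_n}\int\frac{|\partial_{y_n}f_K|^2}{f_K}d\mu_s\leq{\mathcal F}_s .
$$
Thus the $\mu_s$-martingale $(f_K)$ is uniformly integrable, and its limit is a density of $\rho_s$. The relative entropy is at most ${\mathcal F}_s$. By Proposition~\ref{fisher} and Pinsker's inequality we also obtain
\begin{equation}\label{TV}
\|\rho_s-\mu_s\|_{TV}\lesssim\sqrt s,\qquad0<s\leq1/8,
\end{equation}
with a constant independent of $s$.

\subsection{Proof of $\mu_s\ll\rho_s$}
Fix $\sigma$ with $-1/2<\sigma<\min(0,s-1/2)$.

\begin{lem}\label{expint}
For every bounded Borel set $B\subset H^\sigma_0$ and every $n\geq1$, there is $\varepsilon>0$ such that $\int_Be^{\varepsilon|Wy_n|}d\rho_s<\infty$.
\end{lem}
\begin{proof}
On $B$ the variable $Wy_n$ is a combination of $We_1,\dots,We_n$ with bounded coefficients. By Theorem~\ref{old}, $B$ is contained in an event $\{\sum\gamma_l\leq C_0\}$. It is therefore enough to treat $We_k$ on this event. Constants may depend on $k$ and $C_0$. We write
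$$
We_k=\sum_{b\geq k}\Delta_b,\qquad\Delta_b=\sum_{|I|=k,\ b(I)=b}w(I)c_I .
$$
The term $\Delta_k$ is bounded. Let $b>k$. Then $w(I)\lesssim b^{2s}$, and the last interval of $I$ is $[a,b)$ with $b-k\leq a<b$. There are fewer than $k$ other intervals, each of length at most $k$. In the bound \eqref{crude} for $|c_I|$, the sum over the position of one of them is $\lesssim1+\sum\gamma_l$. Hence
$$
|\Delta_b|\lesssim b^{2s}|\zeta_b|\sum_{b-k\leq a<b}|\zeta_a|\lesssim\frac{Y_b}b,\qquad Y_b=\sum_{b-k\leq a\leq b}w_a\gamma_a .
$$

Given the actions and $\theta_1,\dots,\theta_{b-1}$, the variable $\Delta_b$ is a constant multiple of $e^{i\theta_b}$. We integrate the angles one at a time. Given the actions, the expectation of $\exp(\pm\varepsilon\,{\rm Re}\sum_{b>k}\Delta_b)$ is then at most $\prod_{b>k}\cosh(C\varepsilon Y_b/b)$, and the same holds for the imaginary part. Each $Y_b$ is a sum of $k+1$ independent standard exponential variables. So for small $\varepsilon$ we have $\E\cosh^{k+1}(C\varepsilon Y_b/b)\leq1+C'b^{-2}$. The $Y_b$ with $b$ in one residue class modulo $k+1$ are independent. H\"older's inequality over the classes shows that the product has finite expectation.
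\end{proof}

The passage from Lemma~\ref{expint} to quasi-invariance is classical (see \cite{Bog}). Let $e$ be $\cos nx$ or $\sin nx$. By Proposition~\ref{ibp}, $\int\partial_eF\,d\rho_s=\int FV_e\,d\rho_s$ for the functions $F$ considered there, with $|V_e|\lesssim|Wy_n|$. Integrating along $e$, we get for every Borel set $E$
$$
\rho_s(E+te)=\rho_s(E)-\int_0^t\int_{E+t'e}V_e\,d\rho_s\,dt' .
$$
Let $E$ be bounded in $H^\sigma_0$ and put $\varphi(t)=\rho_s(E+te)$. Lemma~\ref{expint} and Jensen's inequality give $|\varphi'|\leq C\varphi\,(1+\log(1/\varphi))$ on bounded intervals. By Osgood's lemma, $\varphi(0)=0$ implies $\varphi\equiv0$. Thus the null sets of $\rho_s$ are preserved by translation by any real trigonometric polynomial of zero mean.

The same is true of $\mu_s$. Hence the set $Z=\{d\rho_s/d\mu_s=0\}$ is invariant under these translations, up to $\mu_s$-null sets. Kolmogorov's zero-one law gives $\mu_s(Z)\in\{0,1\}$, and $\mu_s(Z)=1$ is impossible. Theorem~\ref{main1} is proved.

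\subsection{Proof of Corollary \ref{class}}
Under $\nu_s$ the angles are independent, uniform, and independent of the actions. So $F\rho_s$ is invariant whenever $F$ depends only on the actions. The case $F=1$ and Theorem~\ref{main1} give the quasi-invariance of $\mu_s$.

Conversely, an invariant measure as in the statement has an invariant density $F$ with respect to $\rho_s$. For every $K$ the vector $(\lambda_0,\dots,\lambda_K)$ has a density under $\nu_s$. Since $\omega_{n+1}-\omega_n=2\lambda_n+1$, the frequencies $\omega_n$ are almost surely rationally independent. So all the nonconstant Fourier modes of $F$ in the angles vanish.\qed

\section{On the Lax operator with white noise potential}\label{sec7}
In this section $u_0$ has law $\mu_0$, and $(\chi_j)$ is a regularization by finitely supported functions, so that $u_0^j$ is smooth. We denote by $X_j$ the function $X$ associated with $u_0^j$. Observe that $\cc_j=\E[\overline{\Pi u_0^j}(x)X_j(x)]$. We set
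$$
\xi_j=\big(\overline{\Pi u_0^j}-\cc_j\big)e^{X_j},
$$
and we write $C^\alpha=B^\alpha_{\infty,\infty}$.

\begin{lem}\label{wick}
The sequence $(e^{X_j},e^{-X_j},\Pi\xi_j,(1-\Pi)\xi_j)$ converges in probability in $C^{1/4}\times C^{1/4}\times H^{-1/8}\times C^{-5/8}$.
\end{lem}
\begin{proof}
The gaussian series $X_j$ converges in $C^{1/4}$, which settles the first two components. In terms of Wick products,
$$
\xi_j=\sum_{l\geq0}\xi_j^{(l)},\qquad \xi_j^{(l)}=\frac1{l!}:\overline{\Pi u_0^j}\,X_j^l:\,.
$$
Let $K(z)=\beta^{-1}\sum_{n\geq1}n^{-2}z^n$, and let $[z^k]$ denote the $k$-th Taylor coefficient. For a Fourier multiplier $\psi$, Wick's formula gives
$$
\E|\psi(D)\xi_j^{(l)}(x)|^2\leq\frac1{\beta\,l!}\sum_{n\geq1,\ k\geq0}|\psi(k-n)|^2\,[z^k]K^l .
$$
On the Wiener chaos of order $l+1$ we have $\|\cdot\|_q\leq(q-1)^{(l+1)/2}\|\cdot\|_2$ (see \cite{J}). The series whose coefficients are $O((1+k)^{-2})$ form a Banach algebra, which therefore contains $e^{2qK}$. Hence
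$$
\|\psi(D)\xi_j(x)\|_q^2\lesssim\sum_l(2q)^l\,\E|\psi(D)\xi_j^{(l)}(x)|^2\lesssim\sum_{n\geq1,\ k\geq0}\frac{|\psi(k-n)|^2}{(1+k)^2}.
$$
If $\psi$ is a Littlewood--Paley block of size $L$, the last sum is $O(1)$ for positive frequencies and $O(L)$ for negative frequencies.

In the orthogonal basis of Wick monomials $:\bar g_ng_{n_1}\cdots g_{n_l}:$, the coefficients of $\xi_j^{(l)}$ depend on $j$ only through the factor $\chi_j(n)\chi_j(n_1)\cdots\chi_j(n_l)$. By dominated convergence, each block therefore converges in $L^q$, uniformly in $x$. We conclude by taking $q$ large and using the Besov embeddings.
\end{proof}

\begin{prop}\label{spec}
For every $n\geq0$, the sequences $\lambda_n(u_0^j)+\cc_j$ and $\langle f_n(u_0^j)|Sf_n(u_0^j)\rangle$ converge in probability.
\end{prop}
\begin{proof}
We first drop the index $j$ and write $u=u_0^j$. Since $DX=\Pi u$, we have for $\varphi\in H^1\cap L^2_+$
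$$
(L_u+\cc)(e^X\varphi)=e^X\big(D\varphi-e^{-X}T_\xi\varphi\big).
$$
We claim that $e^{-X}T_\xi:H^{3/4}_+\to H^{-1/8}_+$ is bounded and depends continuously on the four objects of Lemma~\ref{wick}. Here $H^\sigma_+=\Pi H^\sigma$. Indeed, $H^{-1/8}$ is stable under multiplication by $H^{3/4}$ and by $C^{1/4}$, which handles $\Pi\xi$ and $e^{-X}$. In $\Pi(\varphi\,(1-\Pi)\xi)$, a block of $(1-\Pi)\xi$ of size $L$ interacts only with blocks of $\varphi$ of size $L'\gtrsim L$. The $L^2$ norm of this term is thus at most a constant times
$$
\sum_{L\lesssim L'}L^{5/8}(L')^{-3/4}\|(1-\Pi)\xi\|_{C^{-5/8}}\|\varphi\|_{H^{3/4}},
$$
and the claim follows.

The norm of $(D+\kappa)^{-1}:H^{-1/8}_+\to H^{3/4}_+$ is $O(\kappa^{-1/8})$. So for all $\kappa$ larger than a constant which depends only on the norms of the four objects, a Neumann series gives
\begin{equation}\label{resolv}
(L_u+\cc+\kappa)^{-1}=e^X\big(D+\kappa-e^{-X}T_\xi\big)^{-1}e^{-X}.
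\end{equation}
In particular $L_u+\cc+\kappa$ is positive for these $\kappa$.

Let the four objects converge along a subsequence, at a given point of the probability space. For large $\kappa$ the operators \eqref{resolv} converge in norm on $L^2_+$. The limit depends only on $\kappa$ and on the limit of the four objects. It is compact and nonnegative, and it is injective because it has the form of the right-hand side of \eqref{resolv}. By the min-max principle, each $\lambda_n(u_0^j)+\cc_j$ has a finite limit. These limits are at mutual distance at least $1$. So the rank one spectral projectors converge too, and with them $\langle f_n|Sf_n\rangle$. Since every subsequence has an almost surely convergent subsequence in Lemma~\ref{wick}, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec8}
We first show that, as a space-time distribution, a solution depends continuously on its spectral data for a very weak topology. Given $(\zeta,\lambda)\in\C^\N\times\R$, we define
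$$
\widetilde\lambda_n=\lambda+n+\sum_{k\leq n}\gamma_k,\qquad\Omega(I)=\sum_{n\in I}(2\widetilde\lambda_n+1),\qquad Q(t,z)=\sum_Ic_Ie^{it\Omega(I)}z^{|I|}.
$$
We define $p_n(t)$ by the identity of formal series $\sum_{n\geq1}p_n(t)z^n=-DQ/Q$. Since $|c_I|\leq1$ and $\widetilde\lambda_n\geq\lambda+n$, the series giving the coefficients of $Q$ converge absolutely and locally uniformly for ${\rm Im}\,t>0$. So $p_n$ is holomorphic in the upper half-plane, and it is continuous in $(\zeta,\lambda)$.

\begin{lem}\label{weak}
The $p_n$ have distributional boundary values on $\R$, and
$$
{\mathcal V}(\zeta,\lambda)=2\,{\rm Re}\sum_{n\geq1}p_n(t+i0)e^{inx}
$$
defines a continuous map from $\C^\N\times\R$ to ${\mathcal D}'(\R\times\T)$. If $u\in H^\sigma_0$ with $\sigma>-1/2$, and $\cc\in\R$, then ${\mathcal V}(\B(u),\lambda_0(u)+\cc)=(\Phi_tu)(x+2\cc t)$.
\end{lem}
\begin{proof}
Assume first that $\zeta_n\neq0$ exactly for $n\leq N$, and let $\Lambda={\rm diag}(\widetilde\lambda_n)_{n<N}$. By \eqref{minor},
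$$
Q(t,z)=\det\big(1-ze^{it(2\Lambda+1)}M\big),\qquad p_n(t)={\rm Tr}\big((e^{it(2\Lambda+1)}M)^n\big).
$$
The matrix appearing here is the one in G\'erard's explicit formula \cite{G}. Since $M$ is a compression of $S^*$, it is a contraction. Therefore
$$
|p_n(t+i\tau)|\leq\frac{e^{-n\tau(2\lambda+1)}}{1-e^{-2\tau}},\qquad t\in\R,\ \tau>0 .
$$
By density this bound holds for all $\zeta$. For $\varphi\in C_c^\infty(\R)$, the derivative in $\tau$ of $\int p_n(t+i\tau)(\varphi+i\tau\varphi')dt$ is $\tau\int p_n(t+i\tau)\varphi''dt$. Hence the boundary value exists, and it is given by
$$
\langle p_n(\cdot+i0),\varphi\rangle=\int p_n\Big(t+\frac in\Big)\Big(\varphi+\frac in\varphi'\Big)dt-\int_0^{1/n}\!\!\int\tau\,p_n(t+i\tau)\varphi''\,dt\,d\tau .
$$
This expression is continuous in $(\zeta,\lambda)$, and it is $\lesssim n\,e^{|2\lambda+1|}\|\varphi\|_{W^{2,1}}$. The first assertion follows.

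For finitely supported $\zeta$ and $\cc=0$, the second assertion is Proposition~\ref{expan} combined with $\omega_{n+1}-\omega_n=2\lambda_n+1$. It extends to $H^\sigma_0$ by Theorem~\ref{old} and the first assertion. Finally, adding $\cc$ to $\lambda$ multiplies $p_n$ by $e^{2in\cc t}$.
\end{proof}

\subsection{Convergence of the spectral data}
Set $Z_j=(\B(u_0^j),\lambda_0(u_0^j)+\cc_j)$. We show that $Z_j$ converges in probability in $\C^\N\times\R$. Two regularizations can be interlaced into a single one, so the limit will not depend on the regularization.

For fixed $j$, the Fourier truncations of $u_0^j$ converge almost surely in some $H^\sigma_0$ with $\sigma>-1/2$. By Theorem~\ref{old}, we can therefore truncate each $\chi_j$ at a high frequency and change $Z_j$ by an amount which tends to zero in probability. Thus every statement on the convergence of $Z_j$ reduces to finitely supported $\chi_j$. By Proposition~\ref{spec}, the actions and $\lambda_0(u_0^j)+\cc_j$ converge in probability, for every regularization.

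We identify the law by choosing $\chi_j(n)=n^{-s_j}$. Then $u_0^j$ has law $\mu_{s_j}$, and $\cc_j=\sum_kw_k^{-1}$ with $s=s_j$. By \eqref{TV}, the law of $Z_j$ is at total variation distance $o(1)$ from the law of
$$
\Big(\big(g_n/\sqrt{w_n}\big)_{n\geq1},\ -\sum_{k\geq1}\frac{|g_k|^2-1}{w_k}\Big).
$$
Hence $Z_j$ converges in law to $(\zeta,\lambda(\zeta))$, where $\zeta$ has law $\nu_0$ and
$$
\lambda(\zeta)=-\sum_{k\geq1}\Big(\gamma_k-\frac1{\beta k}\Big).
$$
In particular the limiting actions are almost surely positive.

We return to finitely supported $\chi_j$. By Propositions \ref{expan} and \ref{spec}, $c_{\{n\}}(\B(u_0^j))$ converges in probability. By \eqref{cI} its modulus has a positive limit, and its argument is $\theta_{n+1}-\theta_n$. So all the $e^{i\theta_n}$ converge as well.

We have proved that $Z_j\to(\zeta,\lambda(\zeta))$ in probability for every regularization, where $\zeta=:\B(u_0)$ is a measurable function of $u_0$ with law $\nu_0$. By Lemma~\ref{weak},
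$$
v_j={\mathcal V}(Z_j)\longrightarrow v:={\mathcal V}(\zeta,\lambda(\zeta))\quad\hbox{in probability in }{\mathcal D}'(\R\times\T).
$$

\subsection{Continuity in time}
Let $0<s\leq1/8$, let $u$ have law $\rho_s$, and let $\cc=\sum_kw_k^{-1}$. Consider $v^s(t,x)=(\Phi_tu)(x+2\cc t)$. Then $\Pi v^s(t)=-DQ(t)/Q(t)$, where $Q(t,z)$ is defined as above with $\lambda=\lambda_0(u)+\cc$. The law of $Q(t,\cdot)$ does not depend on $t$, so Lemma~\ref{invQ} and \eqref{DX} apply to it.

Uniformly in $s$ we have $\|\widetilde\lambda_n\|_q\lesssim n+1$, and hence $\|\Omega(I)\|_q\lesssim b(I)^2$. For $|t-t'|\leq1$ and $|z|<1$, estimate \eqref{basic} gives
$$
\|Q(t,z)-Q(t',z)\|_q^2\lesssim\sum_bb^{-2}\min\big(1,b^4|t-t'|^2\big)\lesssim|t-t'|^{1/2}.
$$
Let $|z|=e^{-\tau}$ with $\tau\leq1$. By Cauchy's estimate, Lemma~\ref{invQ} and \eqref{DX},
$$
\|\Pi v^s(t,z)-\Pi v^s(t',z)\|_q\lesssim\min\big(\tau^{-1}|t-t'|^{1/4},\tau^{-1/2}\big)\leq\tau^{-(1+\varepsilon)/2}|t-t'|^{\varepsilon/4}
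$$
for $0<\varepsilon<1$. For holomorphic $f$ and $\sigma>1/2$ we have
$$
\|f\|_{H^{-\sigma}}^2\lesssim\int_0^1\!\!\int_\T|f(e^{-\tau+ix})|^2\tau^{2\sigma-1}dx\,d\tau .
$$
Taking $\varepsilon<2\sigma-1$, we obtain for every $q<\infty$
$$
\big\|\,\|v^s(t)-v^s(t')\|_{H^{-\sigma}}\big\|_q\lesssim|t-t'|^{\varepsilon/4},\qquad\big\|\,\|v^s(0)\|_{H^{-\sigma}}\big\|_q\lesssim1 .
$$
These bounds hold for every $\sigma>1/2$, uniformly in $s$. By Kolmogorov's criterion and Rellich's theorem, the laws of $v^s$ are tight in $C([-T,T];H_0^{-\sigma})$.

Now let $\chi_j(n)=n^{-s_j}$. By \eqref{TV}, the laws of $v_j$ are tight in the same space. Since $v_j$ converges in probability as a distribution, every limit law of $(v_j,v_{j'})$ as $j,j'\to\infty$ is carried by the diagonal. Hence $v_j\to v$ in probability in $C([-T,T];H_0^{-\sigma})$. In particular $v$ is continuous and $v(0)=\lim u_0^j=u_0$. This proves (ii).

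\subsection{Invariance}
By (ii), the map $\Psi(\zeta)={\mathcal V}(\zeta,\lambda(\zeta))|_{t=0}$ is defined $\nu_0$-almost everywhere, and $\Psi(\B(u_0))=u_0$ almost surely. Since $\B_*\mu_0=\nu_0$, it follows that $\Psi_*\nu_0=\mu_0$ and that $\B(\Psi(\zeta))=\zeta$ almost surely. This finishes the proof of (i).

For $\lambda=\lambda(\zeta)$ we have $\widetilde\omega_n=\sum_{l<n}(2\widetilde\lambda_l+1)$. The rotations ${\mathcal R}_t:\zeta_n\mapsto e^{it\widetilde\omega_n}\zeta_n$ form a group, and they preserve the actions, $\lambda(\zeta)$ and $\nu_0$. Moreover $c_I({\mathcal R}_t\zeta)=e^{it\Omega(I)}c_I(\zeta)$. So replacing $\zeta$ by ${\mathcal R}_t\zeta$ shifts ${\mathcal V}(\zeta,\lambda(\zeta))$ by $t$ in time. Therefore
$$
\widetilde\Phi_t=\Psi\circ{\mathcal R}_t\circ\B\qquad\mu_0\hbox{-almost surely},
$$
which gives (iii).\qed

\end{document}
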